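\documentclass{scrartcl}
\title{Free Actions of Compact Connected Lie Groups and the Classification of \\ C$^*$-Tensor Categories of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\KOMAoptions{parskip=half, paper=a4, abstract=on}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{expl}[thm]{Example}

\DeclarePairedDelimiter{\scal}{\langle}{\rangle}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Ext}{Ext}
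\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bp}{\mathbf p}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $G$ be a compact connected Lie group. We prove that every rigid C$^*$-tensor category with the fusion rules of $G$ is the representation category of a $q$-deformation of $G$, twisted by a 3-cocycle on the dual of the center. The parameter and the cohomology class are unique, and no braiding is assumed. As a consequence, existence and classification of minimal free actions of $G$ with prescribed spectral bimodules reduce to an index condition and ordinary group cohomology.
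\end{abstract}

\section{Introduction}

The subject of this article is the classification of free actions of compact connected Lie groups on unital C$^*$-algebras. Free actions in the sense of Rieffel \cite{Ri} and Ellwood \cite{El} play the role of principal bundles in noncommutative geometry. For a compact Abelian group $G$ they were classified by Schwieger and Wagner \cite{SW1}, who extended the ergodic case treated in \cite{AH,OPT}. Their answer has three parts. The isotypic components define a homomorphism $\varphi:\widehat G\to\Pic(\cB)$, where $\cB$ is the fixed point algebra. A class in a third cohomology group decides whether a given $\varphi$ comes from an action. If it does, a second cohomology group parametrizes these actions.

For non-Abelian groups, free actions correspond to unitary tensor functors from $\Rep(G)$ to the correspondences over $\cB$ \cite{Ne,SW2,SW3}. This description presupposes an associative multiplication. The counterpart of $\varphi$ is much less, namely a family of isomorphism classes of bimodules that multiply according to the fusion rules of $G$. To decide whether such a family comes from an action, one has to know which associativity constraints these fusion rules admit. This is a nonlinear problem as soon as $G$ is not Abelian.

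That problem has a history of its own. McMullen \cite{Mc} showed that a compact connected group is determined, among groups, by its fusion rules. Doplicher and Roberts \cite{DR} recover a compact group from a tensor category, provided that a symmetry is given. Woronowicz \cite{Wo} asked for all compact quantum groups with the representation theory of $\mathrm{SU}(n)$. The tensor categories with the fusion rules of $\mathrm{SU}(n)$ were determined by Kazhdan and Wenzl \cite{KW} (see \cite{FK} for $n=2$ and \cite{Jo} for C$^*$-categories), and Neshveyev and Yamashita \cite{NY2} used this to solve Woronowicz's problem in the non-Kac case. There are also results for $\mathrm{SO}(3)$ and $\mathrm{SO}(4)$ \cite{Mr,CE}. The results for other types that are known to us need further hypotheses. Tuba and Wenzl \cite{TW} treat orthogonal and symplectic fusion rules in the presence of a braiding, and the characterization of $G_2$ in \cite{MPS} assumes generation by a trivalent vertex.

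We solve the problem for C$^*$-tensor categories and all compact connected Lie groups. Let $k$ be the number of simple factors of $G$ and $Z(G)$ its center. Our main result, Theorem~\ref{thm:main}, says that
\[
(q,[\omega])\longmapsto\Rep(G_q)^\omega
\]
is a bijection from $[1,\infty)^k\times H^3(\widehat{Z(G)},\T)$ onto the set of equivalence classes of rigid C$^*$-tensor categories with the fusion rules of $G$. We assume no braiding, no fiber functor and no set of generating morphisms, and the proof does not use the classification of root systems. For fixed point algebras with trivial center, the classification of \cite{SW1} then carries over to $G$ under an outerness condition that is void for tori (Theorem~\ref{thm:free}). The dual of the center takes the place of the dual group, and the only new obstruction is the value of the index.

The article is organized as follows. After fixing notation, we prove the basic estimate in Section~\ref{sec:general}. Passing from $V\otimes V_\eta$ to $V\otimes V_{\eta+\nu}$ along the Cartan product can only lower the relative highest weight of a component, while it preserves the categorical trace. So the mean relative weight decreases. Being bounded, it converges, and hence in the limit nothing is lowered at all (Theorem~\ref{thm:estimate}).

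In Section~\ref{sec:construction} we use this estimate to restrict an abstract category to a ``maximal torus'' and to ``Levi subgroups''. The Levi subgroups of semisimple rank one provide root operators. Section~\ref{sec:classification} shows that these operators satisfy the Drinfeld--Jimbo relations after a twist, which gives the classification. It also solves the non-Kac case of Woronowicz's problem for every simple group (Corollary~\ref{cor:wor}). Free actions are treated in Section~\ref{sec:free}, and Section~\ref{sec:examples} contains examples.

Several ingredients have a precedent. We enlarge a category by natural transformations as in the Poisson boundary of Neshveyev and Yamashita \cite{NY3}, which for $q$-deformations leads to the maximal torus by work of Izumi \cite{Iz} and Tomatsu \cite{To}. That boundary gives nothing for $q=1$. We therefore replace harmonicity by compatibility with Cartan products, in the spirit of Berezin quantization \cite{Be}. Twisting by cochains on the weight lattice is taken from \cite{NY1}. Finally, we point out that positivity is essential to our estimate. We make no claim about non-unitary categories or about truncated fusion rules at roots of unity.

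\section{Preliminaries and Notations}

In this section we collect the standard facts that are used below. Our reference for C$^*$-tensor categories and compact quantum groups is \cite{NT}.

\subsubsection*{Compact Lie Groups}

Throughout, $G$ is a compact connected Lie group with a fixed maximal torus. We write $P$ for the character lattice of this torus, $(\alpha_i)_{i\in I}$ for the simple roots, $a_{ij}:=\scal{\alpha_j,\alpha_i^\vee}$, and $P^+$ for the set of dominant weights. The simple roots generate a group $Q$ and a monoid $Q^+$. The quotient $\Gamma:=P/Q$ is the dual of $Z(G)$. The irreducible character of highest weight $\lambda$ is $\chi_\lambda$.

For $S\subseteq I$ let $G_S$ be the Levi subgroup with simple roots $(\alpha_i)_{i\in S}$. We write $Q_S$ for its root lattice and $\chi^S_\kappa$ for its irreducible characters. The set
\[
P_S^+:=\{\lambda\in P^+\mid\scal{\lambda,\alpha_i^\vee}=0\text{ for all }i\in S\}
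\]
consists of one-dimensional characters of $G_S$, and $P^+_\emptyset=P^+$. We call $\lambda\in P_S^+$ \emph{regular} if $\scal{\lambda,\alpha_j^\vee}>0$ for all $j\notin S$, and \emph{large} if all these numbers are large. Limits $\lambda\to\infty$ in $P_S^+$ are understood accordingly. We need two well-known consequences of Weyl's character formula.
\begin{itemize}
\item[(F1)] If $\chi_\zeta$ occurs in $\chi_\eta\chi_\nu$, then $\zeta-\eta$ is a weight of $\chi_\nu$, and so $\eta+\nu-\zeta\in Q^+$. The constituents with $\eta+\nu-\zeta\in Q_S$ have the same highest weights and multiplicities as the constituents of $\chi^S_\eta\chi^S_\nu$.
\item[(F2)] Let $\chi$ be a character of $G$. If $\eta\in P^+$ and the numbers $\scal{\eta,\alpha_j^\vee}$, $j\notin S$, are large in terms of $\chi$, then the constituents of $\chi\chi_\eta$ have the same highest weights and multiplicities as those of the $G_S$-character $\chi\chi^S_\eta$.
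\end{itemize}

\subsubsection*{Tensor Categories and Twists}

Unless stated otherwise, C$^*$-tensor categories have direct sums, subobjects and a simple unit. Such a category is \emph{rigid} if all objects have conjugates. In this case the standard solutions of the conjugate equations define a dimension function $d$, spherical traces $\Tr$ and partial traces. We put $\tr:=\Tr/d(V)$ on $\End(V)$.

A \emph{category of type $G$} is a rigid C$^*$-tensor category whose simple objects $V_\lambda$ are labelled by $P^+$ and obey the fusion rules of $G$. An \emph{equivalence} of such categories is a unitary monoidal equivalence that preserves the labels. Every object $V$ has a character $\chi_V$, whose weight multiplicities we denote by $m_V(\mu)$. We abbreviate $d(\lambda):=d(V_\lambda)$. If $V_\zeta\subseteq V\otimes V_\eta$, then $d(\zeta)\ge d(\eta)/d(V)$ by Frobenius reciprocity. Hence
\begin{equation}\label{eq:norm}
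\norm f\le d(V)^2\tr(f)\qquad\text{for all positive }f\in\End(V\otimes V_\eta).
\end{equation}

All cochains are normalized and take values in the circle group $\T$. A category $\cC$ of type $G$ is graded by $\Gamma$. Multiplying its associator by $\omega\in Z^3(\Gamma,\T)$ gives a category $\cC^\omega$ of type $G$ with the same dimension function, and its equivalence class depends only on $[\omega]$. Likewise, $\Hilb_P^\omega$ denotes the category of finite-dimensional $P$-graded Hilbert spaces with associator $\omega\in Z^3(P,\T)$. As $P$ is free Abelian, the class of such an $\omega$ is determined by the alternating tricharacter
\[
\omega^{\mathrm{alt}}(\mu_1,\mu_2,\mu_3):=\prod_{\sigma\in S_3}\omega(\mu_{\sigma1},\mu_{\sigma2},\mu_{\sigma3})^{\operatorname{sgn}\sigma}.
\]
Functions on $P$ act on $P$-graded spaces by multiplication.

\subsubsection*{$q$-Deformations}

A \emph{deformation parameter} is a tuple $q\in[1,\infty)^I$ with $q_i^{a_{ij}}=q_j^{a_{ji}}$. This amounts to one number in $[1,\infty)$ for each of the $k$ simple factors of $G$. Put $[n]_s:=(s^n-s^{-n})/(s-s^{-1})$ and $[n]_1:=n$. For $\mu\in P$ and $n=\scal{\mu,\alpha_i^\vee}$ put
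\[
K^0_i(\mu):=q_i^{\,n},\qquad H_i(\mu):=q_i^{\,n}[n]_{q_i}.
\]
The objects of $\Rep(G_q)$ are the finite-dimensional $P$-graded Hilbert spaces with operators $E_i$ of degree $\alpha_i$ such that
\begin{equation}\label{eq:DJ}
E_iE_j^*-q_i^{-a_{ij}}E_j^*E_i=\delta_{ij}H_i.
\end{equation}
On a tensor product, $E_i$ acts by $E_i\otimes1+K_i^0\otimes E_i$. In terms of $E_i$ and $E_i^*(K_i^0)^{-1}$, these are the Drinfeld--Jimbo relations without the Serre relations. The latter hold automatically. Indeed, every object is an orthogonal sum of irreducible highest weight modules with dominant highest weights, and an irreducible highest weight module for \eqref{eq:DJ} is determined by its highest weight.

The category $\Rep(G_q)$ is of type $G$, and its simple objects have the classical weight multiplicities (see \cite[Section 2.4]{NT}). Its dimension function is $d(\lambda)=\chi_\lambda(e^x)$, where $x$ is the real combination of coroots with $e^{\scal{\alpha_i,x}}=q_i^2$. As $x$ is dominant, $d$ determines $q$. For $q=1$ we recover $\Rep(G)$.

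\section{Categories of Lie Type: Some General Theory}\label{sec:general}

The goal of this section is an asymptotic description of Cartan products in an arbitrary category $\cC$ of type $G$. We may assume that $\cC$ is strict.

For $\eta,\nu\in P^+$ there is an isometry $c_{\eta,\nu}:V_{\eta+\nu}\to V_\eta\otimes V_\nu$, unique up to a phase. For a morphism $f:V\otimes V_\eta\to V'\otimes V_\eta$ we put
\[
\Phi_{\eta,\nu}(f):=(1\otimes c_{\eta,\nu}^*)(f\otimes1)(1\otimes c_{\eta,\nu}):V\otimes V_{\eta+\nu}\to V'\otimes V_{\eta+\nu}.
\]
This does not depend on the phase. The top component of a triple product has multiplicity one, so $\Phi_{\eta+\nu,\nu'}\circ\Phi_{\eta,\nu}=\Phi_{\eta,\nu+\nu'}$.

Now fix $S\subseteq I$. Let $\Pi_{V_\eta,\nu}\in\End(V_\eta\otimes V_\nu)$ be the projection onto the components with highest weight in $\eta+\nu+Q_S$. It extends to a family of projections $\Pi_{U,\nu}\in\End(U\otimes V_\nu)$ that is natural in $U$.

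Given $V$, let $p^\eta_\mu\in\End(V\otimes V_\eta)$ be the isotypic projection of type $\eta+\mu$. It vanishes unless $\mu$ is a weight of $V$. We choose an additive map $\ell:P\to\mathbb R$ with $\ell(\alpha_i)=0$ for $i\in S$ and $\ell(\alpha_j)=1$ for $j\notin S$, and consider the bounded function
\[
h(\eta):=\sum_\mu\ell(\mu)\tr(p^\eta_\mu),\qquad\eta\in P^+.
\]

\begin{lemma}\label{lem:mono}
For all $\eta,\nu,\lambda\in P^+$ the following assertions hold:
\begin{itemize}
\item[\emph{(a)}] $\norm{(1-\Pi_{V\otimes V_\eta,\nu})(1_V\otimes c_{\eta,\nu})}^2\le d(V)^2\,\bigl(h(\eta)-h(\eta+\nu)\bigr)$. In particular, $h(\eta+\nu)\le h(\eta)$.
\item[\emph{(b)}] $d(\eta+\nu+\lambda)/d(\eta+\nu)\le d(\eta+\lambda)/d(\eta)$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $C:=1_V\otimes c_{\eta,\nu}$ and $\Pi:=\Pi_{V\otimes V_\eta,\nu}$. The partial trace of $c_{\eta,\nu}c_{\eta,\nu}^*$ over $V_\nu$ is the scalar $d(\eta+\nu)/d(\eta)$. Therefore $\Phi_{\eta,\nu}$ preserves the normalized traces. It follows that the nonnegative numbers
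\[
\pi(\mu',\mu):=\tr\bigl(\Phi_{\eta,\nu}(p^\eta_{\mu'})\,p^{\eta+\nu}_\mu\bigr)
\]
form a probability distribution with marginals $\tr(p^\eta_{\mu'})$ and $\tr(p^{\eta+\nu}_\mu)$.

The morphism $(p^\eta_{\mu'}\otimes1)Cp^{\eta+\nu}_\mu$ maps a multiple of $V_{\eta+\nu+\mu}$ into a multiple of $V_{\eta+\mu'}\otimes V_\nu$. By (F1) it vanishes unless $\mu'-\mu\in Q^+$, and so does $\pi(\mu',\mu)$. Moreover, it is fixed by $\Pi$ if $\mu'-\mu\in Q_S$ and annihilated by $\Pi$ otherwise. Since $\ell\ge1$ on $Q^+\setminus Q_S$, we obtain
\[
\tr\bigl(C^*(1-\Pi)C\bigr)=\sum_{\mu'-\mu\notin Q_S}\pi(\mu',\mu)\le\sum_{\mu',\mu}\ell(\mu'-\mu)\,\pi(\mu',\mu)=h(\eta)-h(\eta+\nu).
\]
Now (a) follows from \eqref{eq:norm}.

For (b) take $V=V_\lambda$. Then $\pi(\mu',\lambda)=0$ for $\mu'\ne\lambda$, and hence $\tr(p_\lambda^{\eta+\nu})\le\tr(p^\eta_\lambda)$.
\end{proof}

To control the limit of $h$ along the walls of the Weyl chamber we need a fact about classical characters.

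\begin{lemma}\label{lem:HC}
Let $x\in\Hom(P,\mathbb R)$ be dominant, $\nu\in P_S^+$ regular, and $\kappa\in P$ dominant for $G_S$. Then
\[
\lim_{n\to\infty}\chi_{n\nu+\kappa}(e^x)/\chi_{n\nu}(e^x)=\chi^S_\kappa(e^x).
\]
\end{lemma}
\begin{proof}
We use an invariant inner product to regard $x$ and all weights as elements of $i\mathfrak g$. Let $\rho$ be half the sum of the positive roots. Harish-Chandra's integral formula \cite{HC}, combined with Weyl's formula, states that
\[
\chi_\eta(e^x)=\chi_\eta(1)\,\frac{\int_Ge^{\scal{\eta+\rho,\Ad_gx}}\,dg}{\int_Ge^{\scal{\rho,\Ad_gx}}\,dg}.
\]
Let $m_n$ be the probability measure on the orbit $\Ad_G(x)$ with density proportional to $e^{n\scal{\nu,y}}$. The quotient in question is then
\[
\frac{\chi_{n\nu+\kappa}(1)}{\chi_{n\nu}(1)}\cdot\frac{\int e^{\scal{\kappa+\rho,y}}\,dm_n(y)}{\int e^{\scal{\rho,y}}\,dm_n(y)}.
\]
The first factor tends to $\chi^S_\kappa(1)$ by Weyl's dimension formula.

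The measures $m_n$ are $G_S$-invariant and concentrate on the maxima of $\scal{\nu,\cdot}$. A maximum commutes with $\nu$, so it is $G_S$-conjugate to a point $x'$ of the Weyl orbit of $x$ that is dominant for $G_S$. The difference $x-x'$ is a nonnegative combination of simple coroots, and only those in $S$ occur because $\scal{\nu,x-x'}\le0$. Thus $x'$ is dominant, that is, $x'=x$. Consequently, $m_n$ converges to the invariant probability measure on $\Ad_{G_S}(x)$. The claim follows from the integral formula for $G_S$, since $\rho$ differs from its analogue for $G_S$ by a $G_S$-invariant vector.
\end{proof}

\begin{prop}\label{prop:z}
For each $\mu\in P$ the limit $z(\mu):=\lim_{\eta\to\infty}d(\eta+\mu)/d(\eta)$ along $P^+$ exists. We have $z=e^x$ for a dominant $x\in\Hom(P,\mathbb R)$, and $d(V)=\chi_V(e^x)$ for all objects $V$.
\end{prop}
\begin{proof}
For $\mu\in P^+$ the quotient decreases by Lemma~\ref{lem:mono}(b) and is at least $1/d(\mu)$. So the limit exists and is positive. As $P=P^+-P^+$, the same holds for all $\mu$, and $z$ is multiplicative. For large $\eta$, (F2) gives $d(V)d(\eta)=\sum_\mu m_V(\mu)d(\eta+\mu)$. Hence $d(V)=\chi_V(z)=\chi_V(e^x)$, where $x$ is the dominant point in the Weyl orbit of $\log z$. Lemma~\ref{lem:HC} with $S=\emptyset$ now shows that $z=e^x$.
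\end{proof}

We arrive at the estimate on which the rest of the article is based.

\begin{thm}\label{thm:estimate}
For every $S\subseteq I$ and every object $V$, the number
\[
\varepsilon_V(\lambda):=\sup_{\nu\in P^+}\norm{1_V\otimes c_{\lambda,\nu}c_{\lambda,\nu}^*-\Pi_{V\otimes V_\lambda,\nu}}
\]
tends to $0$ as $\lambda\to\infty$ in $P_S^+$.
\end{thm}
\begin{proof}
Let $\lambda\in P_S^+$ be large. By (F1) and (F2), the ranges of both projections decompose like $\chi_V\chi^S_\lambda\chi^S_\nu=\chi_V\chi^S_{\lambda+\nu}$. So the projections are equivalent. Equivalent projections $e,e'$ in a finite-dimensional C$^*$-algebra satisfy $\norm{e-e'}=\norm{(1-e')e}$. Lemma~\ref{lem:mono}(a) therefore gives
\[
\varepsilon_V(\lambda)^2\le d(V)^2\bigl(h(\lambda)-\inf\nolimits_{P^+}h\bigr).
\]
As $h$ decreases, its limit along $P_S^+$ equals $\lim_nh(n\nu)$ for any regular $\nu\in P_S^+$. Write $\chi_V=\sum_\kappa n_\kappa\chi^S_\kappa$. By (F2), Lemma~\ref{lem:HC} and Proposition~\ref{prop:z}, this limit is
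\[
\frac1{d(V)}\sum_\kappa\ell(\kappa)\,n_\kappa\,\chi^S_\kappa(e^x)=\frac1{d(V)}\sum_\mu\ell(\mu)\,m_V(\mu)\,z(\mu).
\]
Here we have used that $\ell$ vanishes on $Q_S$. The right-hand side is also the limit of $h$ along $P^+$, which is $\inf_{P^+}h$.
\end{proof}

\section{Construction of Weights and Root Operators}\label{sec:construction}

We continue with a category $\cC$ of type $G$. In this section we construct categories that behave like $\Rep(G_S)$, and we analyze them for $|S|\le1$.

\subsection{Restriction to Levi Subgroups}

For objects $V,V'$ consider the bounded families $a=(a_\eta)_{\eta\in P^+}$ of morphisms $a_\eta:V\otimes V_\eta\to V'\otimes V_\eta$. Such a family extends uniquely to morphisms $a_U:V\otimes U\to V'\otimes U$ that are natural in $U$. As in \cite{NY3}, composition and adjoints are defined pointwise, and tensor products are defined by
\[
(1_U\otimes a)_\eta:=1_U\otimes a_\eta,\qquad(a\otimes1_U)_\eta:=a_{U\otimes V_\eta}.
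\]
The families with $\lim_{\eta\to\infty}\norm{a_\eta}=0$ form a tensor ideal. The quotient $\cC_\infty$ is a strict C$^*$-tensor category with norm $\limsup_\eta\norm{a_\eta}$. It has the same objects as $\cC$, and its unit need not be simple.

For $f:V\otimes V_\lambda\to V'\otimes V_\lambda$ let $\Phi_\lambda(f)\in\cC_\infty(V,V')$ be the class of the family
\begin{equation}\label{eq:family}
a_\eta:=\Phi_{\lambda,\eta-\lambda}(f),\qquad\eta\in\lambda+P^+.
\end{equation}
We have $\Phi_{\lambda+\nu}\circ\Phi_{\lambda,\nu}=\Phi_\lambda$, so the range of $\Phi_\lambda$ increases with $\lambda$. The map $\Phi_0$ is a tensor functor by which we regard $\cC$ as a subcategory of $\cC_\infty$.

\begin{defn}
For $S\subseteq I$ let $\cP_S(V,V')\subseteq\cC_\infty(V,V')$ be the union of the ranges of the maps $\Phi_\lambda$ with $\lambda\in P_S^+$. We write $\cP:=\cP_\emptyset$, so that $\cC\subseteq\cP_S\subseteq\cP$.
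\end{defn}

\begin{lemma}\label{lem:approx}
Let $\lambda\in P_S^+$, let $f:V\otimes V_\lambda\to V'\otimes V_\lambda$ and $g:V'\otimes V_\lambda\to V''\otimes V_\lambda$, and let $\varepsilon$ be the maximum of $\varepsilon_V(\lambda)$ and $\varepsilon_{V'}(\lambda)$. Then
\[
\norm{\Phi_\lambda(g)\Phi_\lambda(f)-\Phi_\lambda(gf)}\le2\varepsilon\norm g\norm f\qquad\text{and}\qquad\norm{\Phi_\lambda(f)}\ge(1-2\varepsilon)\norm f.
\]
For large $\lambda\in P_S^+$ the map $\Phi_\lambda$ is a bijection onto $\cP_S(V,V')$. The dimension of this space is the inner product of $\chi_V$ and $\chi_{V'}$ over $G_S$.
\end{lemma}
\begin{proof}
For each $\nu$, the assignment $f\mapsto(f\otimes1)\Pi_{V\otimes V_\lambda,\nu}$ preserves products and adjoints, by naturality of $\Pi$. It is isometric, because no $\Pi_{V_\eta,\nu}$ vanishes. Both inequalities follow on replacing the projections $1\otimes c_{\lambda,\nu}c_{\lambda,\nu}^*$ by the projections $\Pi$.

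By Theorem~\ref{thm:estimate}, $\Phi_\lambda$ is therefore injective for large $\lambda$. By (F2), its domain then has the stated dimension. So the increasing ranges stabilize.
\end{proof}

\begin{prop}
The spaces $\cP_S(V,V')$ are closed under adjoints, composition and tensor products.
\end{prop}
\begin{proof}
The assertion about adjoints is clear. The spaces are finite-dimensional, hence closed, so the assertion about composition follows from Lemma~\ref{lem:approx} by letting $\lambda\to\infty$. Furthermore, $1_U\otimes\Phi_\lambda(f)=\Phi_\lambda(1_U\otimes f)$. It remains to treat $a\otimes1_U$, where $a$ is the family \eqref{eq:family} and $\lambda\in P_S^+$.

(i) Let $\eta\in\lambda+P^+$ and $\nu\in P^+$. We claim that $a_\eta\otimes1_{V_\nu}$ and $a_{V_\eta\otimes V_\nu}$ have the same compression by $1\otimes\Pi_{V_\eta,\nu}$.

Let $t:V_\zeta\to V_\eta\otimes V_\nu$ be nonzero with $\eta+\nu-\zeta\in Q_S$, and consider
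\[
(c_{\lambda,\eta-\lambda}\otimes1)t:V_\zeta\to V_\lambda\otimes V_{\eta-\lambda}\otimes V_\nu.
\]
Suppose that a component $V_\xi$ of $V_{\eta-\lambda}\otimes V_\nu$ contributes to this morphism. Then $\lambda+\xi-\zeta$ and $\eta-\lambda+\nu-\xi$ lie in $Q^+$, and their sum lies in $Q_S$. So both lie in $Q_S$. Since $\chi^S_\lambda$ is one-dimensional, (F1) gives $\xi=\zeta-\lambda$. Hence
\[
(c_{\lambda,\eta-\lambda}\otimes1)t=(1\otimes s)c_{\lambda,\zeta-\lambda}\qquad\text{for some }s:V_{\zeta-\lambda}\to V_{\eta-\lambda}\otimes V_\nu.
\]
If $(\zeta',t',s')$ is a second such triple, then
\[
(1\otimes t'^*)(a_\eta\otimes1)(1\otimes t)=(1\otimes c_{\lambda,\zeta'-\lambda}^*)(f\otimes s'^*s)(1\otimes c_{\lambda,\zeta-\lambda}).
\]
This vanishes for $\zeta\ne\zeta'$. For $\zeta=\zeta'$ the scalars $s'^*s$ and $t'^*t$ agree, and we obtain $(t'^*t)a_\zeta$. This proves the claim.

(ii) Let $\lambda'\in P_S^+$ be so large that all highest weights of $U\otimes V_{\lambda'}$ lie in $\lambda+P^+$, and put $g:=a_{U\otimes V_{\lambda'}}$. By (i), the morphisms $g\otimes1_{V_\nu}$ and $a_{U\otimes V_{\lambda'}\otimes V_\nu}$ have the same compression by $1\otimes\Pi_{U\otimes V_{\lambda'},\nu}$. Compressing them by $1\otimes1_U\otimes c_{\lambda',\nu}$ instead, we find
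\[
\norm{\Phi_{\lambda',\nu}(g)-(a\otimes1_U)_{\lambda'+\nu}}\le4\varepsilon_U(\lambda')\norm f\qquad\text{for all }\nu\in P^+.
\]
Letting $\lambda'\to\infty$ shows that $a\otimes1_U$ lies in the closed space $\cP_S(V\otimes U,V'\otimes U)$.
\end{proof}

From now on $\cP_S$ denotes the completion of this category with respect to subobjects. Its unit is simple by Lemma~\ref{lem:approx}. It is rigid, because each of its objects is a subobject of an object of $\cC$.

\subsection{The Weight Functor}

For an object $V$ of $\cC$ let $\bp_\mu\in\cC_\infty(V,V)$ be the class of $(p^\eta_\mu)_\eta$.

\begin{thm}\label{thm:weight}
There are $\omega\in Z^3(P,\T)$ and a unitary monoidal equivalence $F:\cP\to\Hilb_P^\omega$ with the following properties:
\begin{itemize}
\item[\emph{(a)}] For $V\in\cC$ the graded space $F(V)$ has character $\chi_V$. The projection $\bp_\mu$ belongs to $\cP$ and is mapped to the projection onto $F(V)_\mu$.
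\item[\emph{(b)}] The simple objects of $\cP_S$ correspond bijectively, via the characters of their images, to the irreducible characters of $G_S$.
\end{itemize}
\end{thm}
\begin{proof}
(a) Fix an ultrafilter on $P^+$ that tends to infinity. Let $F(V)_\mu$ be the ultraproduct of the Hilbert spaces $\Hom(V_{\eta+\mu},V\otimes V_\eta)$. It has dimension $m_V(\mu)$, and morphisms of $\cC_\infty$ act on these spaces. For a family \eqref{eq:family} the norms $\norm{a_\eta}$ decrease, hence converge, and so $F$ is isometric on $\cP$. It is full by the dimension count in Lemma~\ref{lem:approx}. As every $\mu$ is a weight of some object, $F$ is an equivalence of C$^*$-categories from $\cP$ to $\Hilb_P$. We write $L_\mu$ for the simple object of weight $\mu$.

Take $S=\emptyset$. In the notation of the proof of Lemma~\ref{lem:mono} we have $(p^\eta_\mu\otimes1)\Pi C=\Pi Cp^{\eta+\nu}_\mu$. Thus $\norm{\Phi_\eta(p^\eta_\mu)-\bp_\mu}\le2\varepsilon_V(\eta)$, and so $\bp_\mu\in\cP(V,V)$. By construction $F(\bp_\mu)$ is the projection onto $F(V)_\mu$.

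The definition of the tensor product gives $\bp_\mu\otimes\bp_{\mu'}\le\bp_{\mu+\mu'}$. Hence $L_\mu\otimes L_{\mu'}$ is a multiple of $L_{\mu+\mu'}$. It is nonzero by rigidity, and then simple because $\dim F(V\otimes V')=\dim F(V)\cdot\dim F(V')$. A choice of unitaries $L_\mu\otimes L_{\mu'}\to L_{\mu+\mu'}$ now defines $\omega$ and the monoidal structure of $F$.

(b) Fix $V\in\cC$. For large $\lambda\in P_S^+$ the isomorphism class of the finite-dimensional algebra $\End(V\otimes V_\lambda)$ does not depend on $\lambda$. Approximate matrix units can be perturbed to exact ones. So by Lemma~\ref{lem:approx} the map $\Phi_\lambda$ is arbitrarily close to a $^*$-isomorphism $\End(V\otimes V_\lambda)\to\cP_S(V,V)$ once $\lambda$ is large.

Let $e$ be a minimal projection with range $V_{\lambda+\kappa}$, and let $\tilde e$ be its image under this isomorphism, represented by a family of projections. For large $\nu\in P^+$ the projection $\tilde e_{\lambda+\nu}$ is close to $\Phi_{\lambda,\nu}(e)$. By Theorem~\ref{thm:estimate} its range is therefore isomorphic to that of $(e\otimes1)\Pi_{V\otimes V_\lambda,\nu}$. By (F1) the latter decomposes like $\chi^S_{\lambda+\kappa}\chi^S_\nu$. As $\nu$ is large, it contains $V_{\lambda+\nu+\mu}$ as often as $\mu$ occurs in $\chi^S_\kappa$. Thus the range of $F(\tilde e)$ has character $\chi^S_\kappa$.

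Two minimal projections $e$ are equivalent if and only if they have the same $\kappa$. Since $V$ is arbitrary and every $\kappa$ occurs for some $V$, the assertion follows.
\end{proof}

We call $F$ a \emph{weight functor}. By changing its monoidal structure we may replace $\omega$ with any cohomologous cocycle.

\begin{lemma}\label{lem:formulas}
Let $V\in\cC$, and let $R:1\to\bar V\otimes V$ be part of a standard solution of the conjugate equations in $\cC$.
\begin{itemize}
\item[\emph{(a)}] For $a\in\cP(V,V)$ the scalar $R^*(1\otimes a)R$ is the ordinary trace of $zF(a)$ on $F(V)$.
\item[\emph{(b)}] For $f\in\End(V\otimes V_\lambda)$ we have $(1\otimes\bp_\lambda)f(1\otimes\bp_\lambda)=\Phi_\lambda(f)\otimes\bp_\lambda$, where $\bp_\lambda\in\cP(V_\lambda,V_\lambda)$.
\end{itemize}
\end{lemma}
\begin{proof}
The component of $R^*(1\otimes a)R$ at $\eta$ is the scalar $\Tr(a_\eta)/d(\eta)$. So (a) follows from Proposition~\ref{prop:z}. In (b), both sides have the component $(1\otimes c_{\lambda,\eta})\Phi_{\lambda,\eta}(f)(1\otimes c_{\lambda,\eta}^*)$ at $\eta$.
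\end{proof}

\begin{rmk}\label{rmk:canonical}
The categories $\cP_S$ are canonical. An equivalence of categories of type $G$ induces a unitary monoidal equivalence of the categories $\cP$ that preserves the weights and all subcategories $\cP_S$.

The construction also commutes with twisting by $\psi\in Z^3(\Gamma,\T)$. Indeed, there are no nonzero morphisms between objects of different degree in $\Gamma$, so the scalars $\psi$ cancel in all formulas above. The category attached to $\cC^\psi$ is thus $\cP_S^\psi$, with the same morphisms and the same tensor product of morphisms.
\end{rmk}

\subsection{Semisimple Rank One and the Associator}

We now fix $i\in I$ and write $\alpha:=\alpha_i$, $\cD:=\cP_{\{i\}}$ and $P_0:=\ker\alpha^\vee$. By means of $F$ we regard the objects of $\cD$ as graded Hilbert spaces. According to Theorem~\ref{thm:weight}(b), $\cD$ has the fusion rules of $G_{\{i\}}$, and its one-dimensional objects are the $L_\nu$ with $\nu\in P_0$. There are two cases.
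\begin{itemize}
\item[(A)] $\scal{P,\alpha^\vee}=\Z$. We choose $\kappa\in P$ with $\scal{\kappa,\alpha^\vee}=1$ and put $\nu_0:=2\kappa-\alpha$.
\item[(B)] $\scal{P,\alpha^\vee}=2\Z$. We put $\kappa:=\alpha$ and $\nu_0:=0$.
\end{itemize}
In both cases $P=\Z\kappa\oplus P_0$. Let $X$ be the simple object of $\cD$ with highest weight $\kappa$. It has an orthonormal basis of weight vectors $x_\mu$, where $\mu\in\{\kappa,\kappa-\alpha\}$ in case (A) and $\mu\in\{\alpha,0,-\alpha\}$ in case (B).

The fusion rules provide a nonzero morphism $t$ and, for $\nu\in P_0$, unitaries $\sigma_\nu$ in $\cD$:
\begin{align*}
t&:L_{\nu_0}\to X\otimes X,& t(1)&=\sum\nolimits_\mu t_\mu\,x_{\nu_0-\mu}\otimes x_\mu,\\
\sigma_\nu&:L_\nu\otimes X\to X\otimes L_\nu,&\sigma_\nu(1\otimes x_\mu)&=u_\mu(\nu)\,x_\mu\otimes1.
\end{align*}
They are unique up to scalars, and we normalize $u_\kappa(\nu)=1$.

\begin{lemma}\label{lem:t}
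The numbers $|t_\mu|^2$ are proportional to $z(\mu)$. In particular, none of them vanishes.
\end{lemma}
\begin{proof}
Realize $X$ as the range of a projection $e\in\cD(V,V)$ with $V\in\cC$. Let $e_\mu\le e$ be the projection onto $\C x_\mu$. Lemma~\ref{lem:formulas}(a) gives $\norm{(1\otimes e_\mu)R}^2=z(\mu)$. Decompose $\bar V$ into simple objects of $\cD$. Only copies of $\bar X$ contribute to $(1\otimes e)R$, and each contributes a multiple of one and the same morphism $t':1\to\bar X\otimes X$. So $\norm{(1\otimes e_\mu)t'}^2$ is proportional to $z(\mu)$. Finally, $t$ is a multiple of $1\otimes t'$ under a unitary $L_{\nu_0}\otimes\bar X\to X$.
\end{proof}

\begin{prop}\label{prop:omega}
The cocycle $\omega$ is cohomologous to a cocycle inflated from $\Gamma$.
\end{prop}
\begin{proof}
Let $\nu,\nu'\in P_0$. For $Y,Y'\in\{X,L_{\nu'}\}$ we obtain a unitary $L_\nu\otimes(Y\otimes Y')\to(Y\otimes Y')\otimes L_\nu$ in $\cD$ by moving $L_\nu$ past one factor at a time. On vectors of weights $\mu$ in $Y$ and $\mu'$ in $Y'$, the associators contribute the factor
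\[
b(\mu,\mu'):=\frac{\omega(\mu,\nu,\mu')}{\omega(\nu,\mu,\mu')\,\omega(\mu,\mu',\nu)},\qquad\text{and}\qquad\frac{b(\mu',\mu)}{b(\mu,\mu')}=\omega^{\mathrm{alt}}(\nu,\mu,\mu').
\]

First take $Y=Y'=X$. The range of $t$ is the only one-dimensional subobject of $X\otimes X$, so it is preserved. By Lemma~\ref{lem:t} this means that
\begin{equation}\label{eq:u}
u_{\nu_0-\mu}(\nu)\,u_\mu(\nu)\,b(\nu_0-\mu,\mu)\quad\text{does not depend on }\mu.
\end{equation}
In case (A) we conclude that $\omega^{\mathrm{alt}}(\nu,\kappa,\alpha)=1$. In case (B) this is trivially true.

Next, we may apply $\sigma_{\nu'}$ either before or after moving $L_\nu$. This gives two unitaries $L_\nu\otimes(L_{\nu'}\otimes X)\to(X\otimes L_{\nu'})\otimes L_\nu$ between simple objects of $\cD$, which must be proportional. Their quotient on $1\otimes1\otimes x_\mu$ is $\omega^{\mathrm{alt}}(\nu,\nu',\mu)$. Hence $\omega^{\mathrm{alt}}(\nu,\nu',\alpha)=1$.

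Since $P=\Z\kappa\oplus P_0$, we have shown that $\omega^{\mathrm{alt}}(\cdot,\cdot,\alpha)=1$. This holds for every simple root, so $\omega^{\mathrm{alt}}$ descends to $\Gamma$. Write $\Gamma$ as a direct sum of cyclic groups with generators $\gamma_1,\dots,\gamma_r$. Consider the tricharacter that agrees with $\omega^{\mathrm{alt}}$ on $(\gamma_a,\gamma_b,\gamma_c)$ for $a<b<c$ and is $1$ on all other triples of generators. It is a 3-cocycle on $\Gamma$ with antisymmetrization $\omega^{\mathrm{alt}}$, so its inflation is cohomologous to $\omega$.
\end{proof}

\subsection{Construction of the Root Operators}

We call $(\cC,F)$ \emph{untwisted} if $\omega=1$. By Proposition~\ref{prop:omega} and Remark~\ref{rmk:canonical}, this can always be achieved by twisting $\cC$ with a cocycle on $\Gamma$. In this subsection we assume that $(\cC,F)$ is untwisted, and we keep the notation of the previous one.

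\begin{defn}
A \emph{root operator} for $\alpha$ is a family $E$ of operators of degree $\alpha$ on the objects of $\cD$ that commutes with all morphisms of $\cD$, does not vanish on $X$, and acts on tensor products by
\begin{equation}\label{eq:coprod}
\Delta(E)=E\otimes1+K\otimes E
\end{equation}
for some character $K:P\to\C^\times$.
\end{defn}

We record a computation for later use. Let $E,E'$ be natural operators of degrees $\beta,\beta'$ that satisfy \eqref{eq:coprod} with characters $K,K'$. Suppose that $s:=K(\beta')=\overline{K'(\beta)}$. Then $E'^*K=sKE'^*$ and $\overline{K'}E=sE\overline{K'}$. The mixed terms in the coproduct of $N:=EE'^*-s^{-1}E'^*E$ therefore cancel, and
\begin{equation}\label{eq:skew}
\Delta(N)=N\otimes1+K\overline{K'}\otimes N.
\end{equation}

\begin{thm}\label{thm:root}
Put $q_i:=z(\alpha)^{1/2}\ge1$, and define $K_i^0$ and $H_i$ with this number. There is a root operator $E$ for $\alpha$ with
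\begin{equation}\label{eq:sl2}
EE^*-q_i^{-2}E^*E=H_i.
\end{equation}
All root operators for $\alpha$ have the same character $K$. It satisfies $K(\alpha)=q_i^2$ and $|K|=K_i^0$.
\end{thm}
\begin{proof}
(i) We first determine $K$. By uniqueness of $\sigma_\nu$, each $u_\mu$ is a unitary character of $P_0$. Put $u:=u_{\kappa-\alpha}$. In case (B), \eqref{eq:u} gives $u_{-\alpha}=u^2$. So in both cases $u_\mu/u_{\mu+\alpha}=u$ for consecutive weights of $X$.

An operator $E$ of degree $\alpha$ vanishes on each $L_\nu$. If it is nonzero on $X$ and acts on products by \eqref{eq:coprod}, it follows that it commutes with all $\sigma_\nu$ if and only if $K|_{P_0}=u$. A root operator must also satisfy $\Delta(E)t=0$. In case (A) this says that $K(\kappa)=-t_\kappa/t_{\kappa-\alpha}$. In case (B) write $Ex_{-\alpha}=ax_0$ and $Ex_0=a'x_\alpha$. The condition then reads
\[
t_{-\alpha}K(\alpha)a+t_0a'=0=t_0a'+t_\alpha a,
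\]
which forces $a\ne0$ and $K(\kappa)=t_\alpha/t_{-\alpha}$. Thus $K$ is unique, and $|K|=K_i^0$ by Lemma~\ref{lem:t}.

(ii) Call a tensor product of copies of $X$ and of objects $L_\nu$, $\nu\in P_0$, a \emph{word}. Once $K$ and the action of $E$ on $X$ are given, \eqref{eq:coprod} defines $E$ on all words. Every simple object of $\cD$ is contained in a word. So we obtain a root operator as soon as $E$ commutes with all morphisms between words. The morphisms that commute with $E$ are closed under composition, tensor products and inverses. If $K|_{P_0}=u$, they include the $\sigma_\nu$ and the unitaries $L_\nu\otimes L_{\nu'}\to L_{\nu+\nu'}$. It then suffices to consider words of the form $X^{\otimes n}\otimes L_\nu$.

(iii) In case (A) write $x_+:=x_\kappa$ and $x_-:=x_{\kappa-\alpha}$, and normalize $t(1)=x_+\otimes x_--\gamma\,x_-\otimes x_+$. Then $|\gamma|=q_i$. Define
\[
K|_{P_0}:=u,\qquad K(\kappa):=\gamma,\qquad Ex_-:=q_i^{1/2}x_+.
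\]
The morphism $(1\otimes t^*)(t\otimes1)$ sends $1\otimes x_+$ to $-\bar\gamma\,x_+\otimes1$ and $1\otimes x_-$ to $-\gamma\,x_-\otimes1$. It is a multiple of $\sigma_{\nu_0}$, so $u(\nu_0)=\gamma/\bar\gamma$. This gives $K(\alpha)=\gamma^2/u(\nu_0)=q_i^2$ and $K(\kappa-\alpha)=1/\bar\gamma$. The last equation says that $t^*\Delta(E)=0$. Hence $E$ commutes with both $t$ and $t^*$.

The two zigzag morphisms formed from $t$ and $t^*$ are invertible. By Frobenius reciprocity it is therefore enough to treat morphisms $L_\nu\to X^{\otimes n}$. These vanish unless $n=2m$ and $\nu=m\nu_0$. In that case the dimension of their space is the number of noncrossing pairings of $2m$ points. Each pairing yields a morphism that is built from copies of $t$ and $\sigma_{\nu_0}^{\pm1}$ and so commutes with $E$. Its lexicographically first nonzero term has $x_+$ at the left end and $x_-$ at the right end of each arc, and this term determines the pairing. So these morphisms are linearly independent and form a basis. Thus $E$ is a root operator.

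Both sides of \eqref{eq:sl2} agree on $X$ and on the $L_\nu$. Both act on tensor products by $N\otimes1+|K|^2\otimes N$, where $N$ is the respective side; for the left-hand side this is \eqref{eq:skew}. Hence they agree everywhere.

(iv) In case (B), Tannaka--Krein duality \cite{Wo} identifies the full subcategory generated by $X$ with the representation category of a compact quantum group with the fusion rules of $\mathrm{SO}(3)$. By a theorem of Mrozinski \cite{Mr}, such a quantum group is the quantum automorphism group of a finite-dimensional C$^*$-algebra with a faithful state, whose underlying representation is $1\oplus X$.

Here this algebra is four-dimensional, and the weights define a nontrivial state-preserving circle action on it. So it is $M_2(\C)$, the circle acts by conjugation with diagonal matrices, and the state has a diagonal density. By a theorem of So{\l}tan \cite{So}, the quantum automorphism group is $\mathrm{SO}_s(3)$ for some $s>0$, acting by conjugation with the fundamental representation of $\mathrm{SU}_s(2)$. Our circle is its standard maximal torus.

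The standard generator of $U_s(\mathfrak{sl}_2)$ thus gives an operator $E$ that commutes with all morphisms between powers of $X$. It satisfies \eqref{eq:coprod} with $K(\alpha)=s^2$, and \eqref{eq:sl2} with $s$ in place of $q_i$. We put $K|_{P_0}:=u$. Morphisms $X^{\otimes n}\otimes L_\nu\to X^{\otimes m}\otimes L_{\nu'}$ vanish for $\nu\ne\nu'$ and are of the form $f\otimes1$ otherwise. So $E$ is a root operator by (ii), and $s=q_i$ by (i).
\end{proof}

\section{Classification of Categories of Lie Type}\label{sec:classification}

We now put the root operators together. Let $(\cC,F)$ be untwisted. For each $i\in I$ let $E_i$ be a root operator for $\alpha_i$ as in Theorem~\ref{thm:root}, with character $K_i$. All operators $E_i$ and $E_i^*$ act on the spaces $F(V)$, $V\in\cC$, and commute with the morphisms of $\cC$. We write $\xi_\lambda$ for a unit vector of weight $\lambda$ in $F(V_\lambda)$.

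\begin{lemma}\label{lem:herm}
For all $i,j\in I$ we have $K_i(\alpha_j)=\overline{K_j(\alpha_i)}$. In particular, $q=(q_i)_{i\in I}$ is a deformation parameter.
\end{lemma}
\begin{proof}
For $i=j$ this is contained in Theorem~\ref{thm:root}. For $i\ne j$ choose $\lambda,\lambda'\in P^+$ with
\[
\scal{\lambda,\alpha_j^\vee}=0<\scal{\lambda,\alpha_i^\vee},\qquad\scal{\lambda',\alpha_i^\vee}=0<\scal{\lambda',\alpha_j^\vee},
\]
and put $\xi:=\xi_\lambda$ and $\xi':=\xi_{\lambda'}$. The vectors $E_j^*\xi$, $E_iE_j^*E_i^*\xi$, $E_i^*\xi'$ and $E_iE_j^*\xi'$ vanish, because their weights do not occur. By \eqref{eq:sl2} we have $E_iE_i^*\xi=a\xi$ with $a>0$, and $E_j^*\xi'\ne0$. For $v:=\xi\otimes\xi'$ and $v':=\xi'\otimes\xi$, formula \eqref{eq:coprod} gives
\begin{align*}
E_iE_j^*E_i^*v&=a\,\overline{K_j(\lambda-\alpha_i)}\;\xi\otimes E_j^*\xi'=a\,\overline{K_j(\alpha_i)}^{\,-1}E_j^*v,\\
E_iE_j^*E_i^*v'&=a\,\overline{K_i(\lambda')}\,K_i(\lambda'-\alpha_j)\;E_j^*\xi'\otimes\xi=a\,K_i(\alpha_j)^{-1}E_j^*v'.
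\end{align*}
In the last step we have used that $|K_i(\lambda')|=1$. Both $v$ and $v'$ are images of $\xi_{\lambda+\lambda'}$ under isometries of $\cC$, and $E_j^*v'\ne0$. So the two scalars agree. Taking absolute values yields $q_i^{a_{ij}}=q_j^{a_{ji}}$.
\end{proof}

\begin{lemma}\label{lem:comm}
For $i\ne j$ we have $E_iE_j^*=K_i(\alpha_j)^{-1}E_j^*E_i$.
\end{lemma}
\begin{proof}
Let $N$ be the difference of the two sides. It satisfies \eqref{eq:skew} by Lemma~\ref{lem:herm}. Its degree is $\alpha_i-\alpha_j$, and neither this element nor its negative lies in $Q^+$. Hence $N\xi_\lambda=N^*\xi_\lambda=0$ for all $\lambda\in P^+$.

Consider the isometry $\iota:F(V)\to F(V)\otimes F(V_\lambda)$, $v\mapsto v\otimes\xi_\lambda$. We have just seen that $\Delta(N)\iota=\iota N$ and $\iota^*\Delta(N)=N\iota^*$. So $N$ commutes with $\iota^*F(f)\iota$ for every $f\in\End(V\otimes V_\lambda)$. By Lemma~\ref{lem:formulas}(b) this operator is $F(\Phi_\lambda(f))$. By Theorem~\ref{thm:weight}, every weight projection of $F(V)$ is of this form. As $N$ has nonzero degree, we conclude that $N=0$.
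\end{proof}

It remains to remove the phases of the characters $K_i$. Call a 2-cochain $J$ on $P$ \emph{admissible} if its coboundary is inflated from $\Gamma$ (cf.~\cite{NY1}). In this case the identity
\begin{equation}\label{eq:J}
J(\mu,\mu')\,J(\mu+\mu',\mu'')=J(\mu',\mu'')\,J(\mu,\mu'+\mu'')
\end{equation}
holds whenever one of the three arguments lies in $Q$. It follows that
\[
\theta_J:Q\times P\to\T,\qquad\theta_J(\beta,\mu):=J(\beta,\mu)/J(\mu,\beta),
\]
is a bicharacter. Composing the unitaries $F(V)\otimes F(V')\to F(V\otimes V')$ with $J$ gives a weight functor $F_J$ for which $(\cC^{\partial J},F_J)$ is untwisted. This fixes our sign convention for $\partial$.

\begin{lemma}\label{lem:J}
The following assertions hold:
\begin{itemize}
\item[\emph{(a)}] The root operators for $\alpha_i$ with respect to $F_J$ have the character $K_i\cdot\theta_J(\alpha_i,\cdot)$.
\item[\emph{(b)}] Every bicharacter $\theta:Q\times P\to\T$ that is alternating on $Q$ equals $\theta_J$ for some admissible $J$.
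\item[\emph{(c)}] If $J$ is admissible and $\theta_J=1$, then $\partial J$ is a coboundary on $\Gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The coproduct for $F_J$ is $J^*\Delta(\cdot)J$. Write $\alpha=\alpha_i$, and put $E'v:=J(\alpha,\mu)E_iv$ for $v$ of weight $\mu$. On vectors of weights $(\mu,\mu')$ the new coproduct of $E'$ is
\[
J(\alpha,\mu+\mu')\,J(\mu,\mu')\left(\frac{E_i\otimes1}{J(\alpha+\mu,\mu')}+\frac{K_i\otimes E_i}{J(\mu,\alpha+\mu')}\right).
\]
By \eqref{eq:J} for $(\alpha,\mu,\mu')$ and for $(\mu,\alpha,\mu')$, this equals $E'\otimes1+\theta_J(\alpha,\mu)K_i\otimes E'$.

(b) Since $Q$ is free, there is a bicharacter $B_0$ on $Q$ with $B_0(\beta,\beta')/B_0(\beta',\beta)=\theta(\beta,\beta')$. Since $\T$ is divisible, it extends to a bicharacter $B_2$ on $P\times Q$. The bicharacter $B_1(\beta,\mu):=\theta(\beta,\mu)B_2(\mu,\beta)$ on $Q\times P$ also extends $B_0$. Choose representatives $r$ of the cosets of $Q$, including $0$, and put
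\[
J(r+\beta,r'+\beta'):=B_1(\beta,r')\,B_2(r,\beta')\,B_0(\beta,\beta').
\]
Then $J(\mu+\beta,\mu')=B_1(\beta,\mu')J(\mu,\mu')$ and $J(\mu,\mu'+\beta)=B_2(\mu,\beta)J(\mu,\mu')$ for all $\beta\in Q$. These two rules show that $\partial J$ is $Q$-periodic in each variable and that $\theta_J=\theta$.

(c) Multiplying $J$ by a coboundary changes neither $\partial J$ nor $\theta_J$. The restriction of $J$ to $Q$ is a symmetric cocycle, hence a coboundary, so we may assume that it is $1$. Put $g(\beta+r):=J(\beta,r)$. Then $g=1$ on $Q$, and \eqref{eq:J} gives $J(\beta,\mu)=g(\beta+\mu)/g(\mu)$. So we may even assume that $J=1$ on $Q\times P$. As $\theta_J=1$, we then have $J=1$ on $P\times Q$ as well. Now \eqref{eq:J} shows that $J$ descends to $\Gamma$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $G$ be a compact connected Lie group and $\cC$ a rigid C$^*$-tensor category with the fusion rules of $G$. Then there are a unique deformation parameter $q$ and a unique class $[\omega]\in H^3(\widehat{Z(G)},\T)$ for which there is a label-preserving unitary monoidal equivalence
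\[
\cC\simeq\Rep(G_q)^\omega.
\]
We have $q=1$ if and only if $d(V_\lambda)=\chi_\lambda(1)$ for all $\lambda\in P^+$.
\end{thm}
\begin{proof}
(i) For the existence we may twist $\cC$ by cocycles on $\Gamma$ as often as we like. So let $(\cC,F)$ be untwisted. Define a bicharacter on $Q\times P$ by $\theta(\alpha_i,\cdot):=|K_i|/K_i$. It is alternating on $Q$, by Lemma~\ref{lem:herm} and because $K_i(\alpha_i)>0$. By Lemma~\ref{lem:J}(a) and (b), a further twist arranges that $K_i=K_i^0$ for all $i$.

Choose root operators for this new pair as in Theorem~\ref{thm:root}. By \eqref{eq:sl2} and Lemma~\ref{lem:comm} they satisfy \eqref{eq:DJ}. Hence $F$ lifts to a unitary tensor functor $\cC\to\Rep(G_q)$. The image of $V_\lambda$ has character $\chi_\lambda$, so it is the simple object with label $\lambda$. The functor is therefore an equivalence.

(ii) The dimension function determines $q$, which also proves the last assertion. For the uniqueness of $[\omega]$ we have to show that an equivalence $\Theta:\cC^\psi\to\cC$ can only exist if $\psi\in Z^3(\Gamma,\T)$ is a coboundary. Twisting both sides, we may assume that $(\cC,F)$ is untwisted.

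By Remark~\ref{rmk:canonical}, $\Theta$ extends to an equivalence $\cP^\psi\to\cP$ that preserves the weights and the subcategories $\cP_{\{i\}}$. All simple objects of $\cP$ are invertible. So $F\circ\Theta$ is unitarily monoidally isomorphic to $F_J$ for a 2-cochain $J$ on $P$ with $\partial J=\psi$. Transporting $E_i$ along $\Theta$ gives a root operator for $F_J$ with character $K_i$. By Lemma~\ref{lem:J}(a) and the uniqueness in Theorem~\ref{thm:root}, we get $\theta_J=1$. Lemma~\ref{lem:J}(c) completes the proof.
\end{proof}

In particular, Theorem~\ref{thm:main} determines the representation category of every compact quantum group with the fusion rules of $G$. Under Woronowicz's condition on the dimensions we can say more. For $\mathrm{SU}(n)$ the following result is due to Neshveyev and Yamashita \cite{NY2}.

\begin{cor}\label{cor:wor}
Suppose that the Lie algebra of $G$ is simple. Let $H$ be a compact quantum group, not of Kac type, whose irreducible representations have the fusion rules and the dimensions of those of $G$. Then $H$ is obtained from $G_q$, for some $q\ne1$, by conjugating the dual coproduct with an admissible 2-cochain on $P$.
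\end{cor}
\begin{proof}
By the proof of Theorem~\ref{thm:main} we can identify $\Rep(H)$ with some $\Rep(G_q)^\omega$ in such a way that the weight functor is the forgetful functor. As $H$ is not of Kac type, all $q_i$ exceed $1$. The group $\Gamma$ is generated by two elements, so $\omega^{\mathrm{alt}}=1$ and $\omega=\partial J$ for an admissible $J$. Let $H_0$ be the compact quantum group defined by the fiber functor $F_J$. It is coamenable, since it has the fusion rules and dimensions of $G$ \cite[Section 2.7]{NT}.

Let $H_1$ be the maximal Kac quantum subgroup of $H_0$. It contains the maximal torus. By Lemma~\ref{lem:formulas}(a), the Woronowicz character of $H_0$ acts by $z^{\pm1}$, and this operator is an $H_1$-intertwiner because $H_1$ is of Kac type. Since $z(\alpha_i)>1$ for all $i$, the projection onto $\C\xi_\lambda$ is one of its spectral projections on $F(V_\lambda)$. Lemma~\ref{lem:formulas}(b) now shows that all morphisms of $\cP$ are $H_1$-intertwiners. So $H_1$ is the maximal torus.

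By \cite{NY2}, every dimension-preserving unitary fiber functor of a coamenable compact quantum group factors through its maximal Kac quantum subgroup. The fiber functor of $H$ thus differs from $F_J$ by a 2-cocycle on $P$.
\end{proof}

\section{Free Actions and Group Cohomology}\label{sec:free}

In this section we return to the classification of free actions. Let $\cB$ be a unital C$^*$-algebra with trivial center. We write $\Corr(\cB)$ for the C$^*$-tensor category of right Hilbert $\cB$-modules with a unital left action of $\cB$ by adjointable operators. A correspondence $M$ has \emph{finite index} if it has a conjugate, and $d(M)^2$ is then its minimal index.

A C$^*$-dynamical system $(\cA,G,\alpha)$ with $\cA^G=\cB$ has the spectral correspondences $M_\cA(V):=(\cA\otimes V)^G$ for $V\in\Rep(G)$. We use the following duality theorem \cite{Ne,SW3}. The assignment $\cA\mapsto M_\cA$ is a bijection between free systems, up to equivariant isomorphisms that fix $\cB$ pointwise, and unitary tensor functors $\Rep(G)\to\Corr(\cB)$, up to unitary monoidal isomorphism. Our classifying datum forgets all the multiplication maps of such a functor.

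\begin{defn}\label{def:datum}
A \emph{spectral datum} $\varphi$ for $(\cB,G)$ is a family of isomorphism classes of finite index correspondences $M_\lambda$, $\lambda\in P^+$, such that
\begin{enumerate}
\item $M_0\cong\cB$, and the products $M_\lambda\otimes_\cB M_{\lambda'}$ decompose according to the fusion rules of~$G$;
\item each $M_\lambda$ is irreducible, and $M_\lambda\not\cong M_{\lambda'}$ whenever $0\ne\lambda-\lambda'\in Q$.
\end{enumerate}
We write $\Ext(\cB,G,\varphi)$ for the set of equivalence classes of free systems with fixed point algebra $\cB$ and $M_\cA(V_\lambda)\cong M_\lambda$ for all $\lambda$.
\end{defn}

\begin{rmk}
For a torus, a spectral datum is just a homomorphism $\widehat G\to\Pic(\cB)$, as in \cite{SW1}. In general we have $\Hom(\cB,M_\cA(V))=((\cB'\cap\cA)\otimes V)^G$. By Frobenius reciprocity, a free system therefore yields a spectral datum if and only if $\cB'\cap\cA^{Z(G)}=\C$. This includes all free actions that are minimal, that is, for which $\cB'\cap\cA=\C$.
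\end{rmk}

Given $\varphi$, place $M_\lambda$ in degree $\lambda+Q\in\Gamma$. The finite direct sums of these graded correspondences, with degree-preserving morphisms, form a category $\cC_\varphi$ of type $G$. Indeed, if $\bar\lambda$ is the highest weight of the dual representation, then $\cB\subseteq M_{\bar\lambda}\otimes_\cB M_\lambda$, so that $M_{\bar\lambda}$ is the conjugate of $M_\lambda$. Theorem~\ref{thm:main} attaches to $\cC_\varphi$ a deformation parameter $q(\varphi)$ and a \emph{characteristic class}
\[
\chi(\varphi)\in H^3\bigl(\widehat{Z(G)},\T\bigr).
\]

\begin{thm}\label{thm:free}
Let $G$ be a compact connected Lie group, $\cB$ a unital C$^*$-algebra with trivial center, and $\varphi$ a spectral datum for $(\cB,G)$. Then the following assertions hold:
\begin{itemize}
\item[\emph{(a)}] The set $\Ext(\cB,G,\varphi)$ is non-empty if and only if $d(M_\lambda)=\chi_\lambda(1)$ for all $\lambda\in P^+$ and the class $\chi(\varphi)$ vanishes.
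\item[\emph{(b)}] In this case $H^2(\widehat{Z(G)},\T)$ acts simply transitively on $\Ext(\cB,G,\varphi)$ by twisting the multiplication.
\end{itemize}
\end{thm}
\begin{proof}
A unitary tensor functor $M:\Rep(G)\to\Corr(\cB)$ inherits a $\Gamma$-grading from $\Rep(G)$, and natural transformations preserve this grading. If $M(V_\lambda)\cong M_\lambda$ for all $\lambda$, then $M$ is therefore a label-preserving equivalence $\Rep(G)\to\cC_\varphi$. By the duality theorem, $\Ext(\cB,G,\varphi)$ is the set of isomorphism classes of such equivalences. Part (a) now follows from Theorem~\ref{thm:main}.

If this set is non-empty, the group of isomorphism classes of label-preserving unitary monoidal autoequivalences of $\Rep(G)$ acts simply transitively on it. This is the group of invariant unitary 2-cocycles on the dual of $G$ modulo coboundaries of central unitaries. By a theorem of Neshveyev and Tuset \cite{NT2}, inflation identifies it with $H^2(\widehat{Z(G)},\T)$ for every compact connected group $G$.
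\end{proof}

\section{Examples}\label{sec:examples}

We close by spelling out the results in some special cases. In the first three examples, $\cB$ is any unital C$^*$-algebra with trivial center.

\begin{expl}
Let $G$ be simple with trivial center, for instance $G_2$, $F_4$, $E_8$, $\mathrm{PU}(n)$ or $\mathrm{SO}(2n+1)$. Then the categories $\Rep(G_q)$ are the only rigid C$^*$-tensor categories with the fusion rules of $G$. In particular, such a category admits a braiding, and it admits a unitary symmetry if its dimensions are the classical ones. Every spectral datum with the classical dimensions comes from exactly one free action of $G$. For these groups the symmetry required in the Doplicher--Roberts theorem \cite{DR} is thus a consequence of the fusion rules and the dimensions.
\end{expl}

\begin{expl}
Let $G$ be simple and simply connected. The table gives the number of labelled categories of type $G$ for each $q$, and the number of free actions for each realizable spectral datum.
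\[
\begin{array}{l|cccccc}
&A_{n-1}&B_n,\,C_n,\,E_7&D_{2m+1}&D_{2m}&E_6&G_2,\,F_4,\,E_8\\\hline
\text{categories}&n&2&4&8&3&1\\
\text{free actions}&1&1&1&2&1&1
\end{array}
\]
The first entry recovers the unitary form of the Kazhdan--Wenzl theorem \cite{KW,Jo}.
\end{expl}

\begin{expl}
For $G=\mathrm U(n)$ we have $\Gamma=\Z$, so both cohomology groups vanish. Every spectral datum with the classical dimensions comes from a unique free action. For $n=1$ this is the familiar correspondence between free circle actions and elements of $\Pic(\cB)$. For an arbitrary torus we have $\Gamma=\widehat G$, the condition on the dimensions is void, and Theorem~\ref{thm:free} reduces to the classification of \cite{SW1} for such $\cB$.
\end{expl}

\begin{expl}
All values of the invariants occur. By \cite{BHP}, every countably generated rigid C$^*$-tensor category is equivalent to a full category of finite index bimodules over the free group factor $L(\mathbb F_\infty)$. Applying this to $\Rep(G_q)^\omega$ gives a spectral datum $\varphi$ for $(L(\mathbb F_\infty),G)$ with $q(\varphi)=q$ and $\chi(\varphi)=[\omega]$. Hence neither condition in Theorem~\ref{thm:free}(a) can be omitted.
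\end{expl}

\end{document}
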